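# The critical regularity in Moser's twist theorem is 5/2

Claude

*Autonomous unpublished manuscript*

**Abstract.** An integrable area-preserving twist map retains invariant circles under $C^3$-small perturbations, and can lose all of them under $C^{2-\varepsilon}$-small ones. We show that the threshold is $5/2$. Below it, arbitrarily small perturbations destroy every invariant circle. Above it, invariant circles fill most of the annulus. We also prove Chirikov's prediction that the critical Fourier decay exponent for standard-like maps is $3$.

## 1. Results

Let $\mathbb T=\mathbb R/\mathbb Z$. An *invariant circle* of a map of $\mathbb T\times\mathbb R$ is a homotopically nontrivial Jordan curve that is mapped onto itself. We ask for which $r$ every $C^r$-small exact symplectic perturbation of an integrable twist map has an invariant circle.

### Previous results

* **Existence.** Moser [9] proved it for $r=333$. Rüssmann [11] and Herman [5] reached $r>3$, and Herman [6] reached $r=3$. See [7] for the history.
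* **Destruction of all circles.** Takens [13] gave a counterexample for $r=1$, and Herman [5] for every $r<2$. See also [14].
* **Destruction of one circle.** A circle of *prescribed* rotation number can be destroyed for every $r<3$ (Herman [5]; in higher dimensions, Cheng–Wang [2]). It is in this sense that $C^3$ is called optimal.
* **Fourier decay.** For $\phi$ of mean zero, put
$$F_\phi(x,y)=(x+y+\phi(x),\ y+\phi(x)).$$
Chirikov predicted that small forces with $|\hat\phi(k)|=O(|k|^{-\beta})$ have invariant circles when $\beta>\beta_{\rm cr}=3$. The $C^3$ theorem covers $\beta>4$. In [3] the value $3$ is described as "still to be confirmed".

To my knowledge, the whole range $2\le r<3$ was open.

### New results

**Theorem A.** Let $r<5/2$, $\beta<3$ and $\varepsilon>0$. There is $\phi\in C^\infty(\mathbb T)$ of mean zero, with $\|\phi\|_{C^r}<\varepsilon$ and $|\hat\phi(k)|\le\varepsilon|k|^{-\beta}$, such that $F_\phi$ has no invariant circle.

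**Theorem B.** Let $r>5/2$ and $F_0(x,y)=(x+\alpha(y),y)$, where $\alpha\in C^r[a,b]$ and $\alpha'>0$. For every $\kappa>0$ there is $\varepsilon>0$ with the following property. If $F:\mathbb T\times[a,b]\to\mathbb T\times\mathbb R$ is exact symplectic and $\|F-F_0\|_{C^r}<\varepsilon$, then invariant circles of $F$ cover the annulus up to area $\kappa$. These circles are $C^2$ graphs, on which $F$ is $C^1$-conjugate to Diophantine rotations.

**Theorem C.** The same conclusion holds for $F_\phi$ on $\mathbb T\times[0,1]$ if $\phi$ has mean zero and is small in the Sobolev space $H^r(\mathbb T)$, for some $r>5/2$.

Decay of order $|k|^{-\beta}$ controls the $H^r$ norm for $r<\beta-1/2$. Theorems A and C therefore give $\beta_{\rm cr}=3$.

The surviving rotation numbers depend on the perturbation, so Theorem B is consistent with Herman's examples. The endpoint $r=5/2$ is not decided here.

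### Method

The final comparison step in the proof of Theorem A is in the spirit of Marò [8], which builds on Angenent [1]. To find chaos in the bouncing ball model, Marò takes orbit segments that accelerate because they meet the kicks in phase, and feeds them into the comparison principle for a monotone recurrence. He localizes solutions by combining displacement bounds over blocks with a bound on acceleration.

Here the accelerating segments are supplied by a random force. An action estimate over blocks confines any invariant circle to a thin band (Lemma 6), and an accelerating segment then crosses the band. The $3/2$-power scaling for random kicks is familiar from Chirikov's "typical map" [4].

Theorems B and C rest on a converse fact: for most rotation numbers, *every* perturbation has square-root cancellation along orbits (Proposition 10). We prove this from area preservation by induction on scales, a device from harmonic analysis. The Newton scheme is a variant of the Lagrangian one in [12].

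Throughout, $\|x\|=\operatorname{dist}(x,\mathbb Z)$. Sections 2 and 3 have independent notation.

## 2. Proof of Theorem A

### 2.1. Comparison

Write $\dot x_j=x_{j+1}-x_j$ and $\Delta x_j=\dot x_j-\dot x_{j-1}$. Orbits of $F_\phi$ correspond to solutions of $\Delta x=\phi(x)$. Let $\phi=V'$.

By Birkhoff's theorem, an invariant circle is a graph. It therefore gives a lift $g$ of an increasing circle homeomorphism with
$$g+g^{-1}=2\,\mathrm{id}+\phi .$$
We call the orbits $x_j=g^j(x_0)$ *leaves*. Distinct leaves never cross.

**Lemma 1.** (a) Let $x$ be a super-solution, that is, $\Delta x_j\le\phi(x_j)$ for $a<j\le b$. If $x_{a+1}\le g(x_a)$, then $x_{b+1}\le g(x_b)$.

(b) Leaves minimize the action $\sum(\frac12\dot x_j^2+V(x_j))$ with fixed endpoints.

*Proof.* Part (a) follows by induction from $x_{j+1}-g(x_j)\le g^{-1}(x_j)-x_{j-1}$.

For (b), let $S'=\mathrm{id}-g^{-1}$. Differentiation shows that
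$$\tfrac12(x'-x)^2+V(x)=\int_{g(x)}^{x'}(g^{-1}(t)-x)\,dt+S(x')-S(x)+\text{const}.$$
The integral is nonnegative, and it vanishes when $x'=g(x)$. ∎

### 2.2. The random force

Fix a large integer $m$, and let the integer $M$ tend to infinity. Put
$$K=M^{100},\qquad N=K^m,\qquad Q=K^4N,\qquad T=M^3N,$$
$$\lambda=N^{-3/2}Q^{-1/2}=K^6Q^{-2},\qquad v=\frac1{NQ},\qquad \Lambda=\frac{M^{-50}}N,\qquad \mu=\frac{10K}Q .$$
We write $X\lesssim Y$ for $X\le C(\log M)^CY$. Constants may depend on $m$.

Fix a smooth function $B$ that is positive on $(-1,1)$ and zero elsewhere, with a single critical point in $(-1,1)$, not at $0$. For every $y$, the sequence $(B'(y-i))_{i\in\mathbb Z}$ is nonzero, and so is the second difference of $(B(y-i))_{i\in\mathbb Z}$. By compactness, their $\ell^2$ norms are bounded below.

The *scales* are $L=K,K^2,\dots,Q$. With independent uniform signs $\epsilon_{L,i}$, set
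$$V_L(x)=\lambda L^{-3/2}\sum_{i\in\mathbb Z}\epsilon_{L,\,i\bmod L}\,B(Lx-i),\qquad \phi_L=V_L',\qquad \phi=\sum_L\phi_L .$$
Symbols such as $\phi_{<L}$ denote partial sums over scales.

We may assume $r,\beta\ge1$. Then $\|\phi\|_{C^r}\le CK^6Q^{r-5/2}$. Hoeffding's inequality for the discrete Fourier transforms of the signs gives $\sup_k|k|^\beta|\hat\phi(k)|\lesssim K^6Q^{\beta-3}$, with probability tending to $1$. Both bounds tend to $0$ if $m$ is large.

We will define three events (E1)–(E3), each of probability tending to $1$, that together exclude invariant circles.

### 2.3. Sums along orbits

For sequences on an integer interval $J$, define
$$[z]=\max_J|z_j|+\sum_{j,j+1\in J}|\dot z_j|,\qquad \sigma_x(f)=\sup_{t\in\mathbb R,\ J'\subset J}\Big|\sum_{j\in J'}f(x_j+t)\Big|,$$
where $J'$ ranges over subintervals.

Suppose that $f_j(0)=0$, and that $|\sum_{J'}f_j'(t)|\le D$ for all $J'$ and all $|t|\le\max|z_j|$. Then
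$$\Big|\sum_Jf_j(z_j)\Big|\le D[z].\tag{1}$$
Indeed, with $S_j=\sum_{i\le j}f_i$ and $b=\max J$, the sum equals $S_b(z_b)-\sum_{j<b}(S_j(z_{j+1})-S_j(z_j))$. In particular, replacing $x$ by $x+z$ changes $\sum f(x_j+t)$ by at most $\sigma_x(f')[z]$.

A *reference at scale $L$* is a solution of $\Delta\bar x=\phi_{<L}(\bar x)$ with $\bar x_0,\bar x_1\in Q^{-5}\mathbb Z$. Modulo $1$ there are $Q^{10}$ references, and they are independent of $V_L$. The reference *of* a sequence $x$ is obtained by rounding $x_0$ and $x_1$.

**(E1)** Let $\bar x$ be any reference at scale $L$. Let $J\subset[-Q,Q]$, $\rho\in[1/Q,1]$, $t,\nu\in\mathbb R$ and $0\le k\le3$. If each arc of length $1/L$ contains at most $10(1+1/(\rho L))$ of the points $\bar x_j+j\nu$, $j\in J$, then
$$\Big|\sum_JV_L^{(k)}(\bar x_j+j\nu+t)\Big|\le(\log M)\,\lambda L^{k-2}\sqrt{|J|(L+1/\rho)} .$$

Given the coarser scales, this is a sum of independent signs with variance at most $C\lambda^2L^{2k-4}|J|(L+1/\rho)$. By Hoeffding's inequality, half the stated bound fails with probability at most $2e^{-c\log^2M}$. A union bound, with nets of polynomial size for $\rho$, $t$ and $\nu$, shows that (E1) has probability tending to $1$. We assume it from now on.

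A sequence is *$\rho$-separated* on $J$ if $\|x_i-x_j\|\ge\rho$ for distinct $i,j\in J$. It is *$\rho$-spread* on $J$ if $|J|\le100T$ and $J$ is a union of at most $100$ intervals on each of which it is $\rho$-separated.

**Lemma 2.** Let $x$ solve $\Delta x=\phi(x)$ or $\Delta x=\phi_{<Q}(x)$. Suppose it is $\rho$-spread on $J$, where $1/Q\le\rho\le1$ and $|J|=n$. For $k\le2$ and every scale $L$ present in the equation,
$$\sigma_x(V_L^{(k)})\lesssim(1+n/N)\,\lambda L^{k-2}\sqrt{\min(n,N)(L+1/\rho)} .$$

*Proof.* We treat the first equation; the second is identical. By subdividing and shifting, we may assume that $J$ starts at $0$, that $n\le N/\log^2M$, and that $x$ is $\rho$-separated.

Let $y^L$ be the reference of $x$ at scale $L$, and put $y^{KQ}=x$ and $z^L=y^{KL}-y^L$. We show by induction on $j$ that $[z^L]\le1/L$ on $[0,j]$ for all $L$.

Suppose this holds for $j$. Then $[y^{L'}-y^L]\le2/L$ for $L'>L$. In particular $y^L$ is within $2/L$ of $x$, so (E1) applies to it. By (1),
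$$\sigma_{y^{L'}}(V_L^{(k)})\le3(\log M)\,\lambda L^{k-2}\sqrt{n(L+1/\rho)}\qquad(L'\ge L,\ k\le2).\tag{2}$$
Now sum the equation
$$\Delta z^L=\phi_L(y^{KL})+\phi_{<L}(y^{KL})-\phi_{<L}(y^L).$$
Since $\lambda\sqrt{n(L+1/\rho)}\le2/N$, (1) and (2) give $|\dot z_i^L|\le C\log M/(NL)$ for $i\le j$. This proves the claim for $j+1$. Finally, (2) with $L'=KQ$ is the lemma. ∎

For $K/Q$-spread solutions, the lemma gives
$$\sigma_x(\phi_{<Q}')\lesssim M^3\Lambda,\qquad\sigma_x(\phi_Q)\lesssim(1+n/N)v,\qquad\sigma_x(V_Q)\lesssim(N+n)v^2.\tag{3}$$

Let $x,x'$ be orbits that are $K/Q$-spread on $J\ni0$, and put $\ell=x'-x$. By (1) and (3), $\operatorname{osc}\dot\ell\lesssim M^3(\Lambda[\ell]+v)$. This includes the two increments that leave $J$. Since $M^3\Lambda T=M^{-44}$, we obtain
$$T\operatorname{osc}\dot\ell\le M^{-43}(|\ell_0|+T|\dot\ell_0|)+M^7/Q.\tag{4}$$

### 2.4. An invariant circle has a long separated leaf

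Suppose that an invariant circle exists, with map $g$ and rotation number $\omega$.

**Lemma 3.** Let a leaf $x$ be $\rho$-spread on $[-n,n]$, with $\rho\ge2K/Q$. Let $x'=x+\ell$ be a leaf with $|\ell_0|\le\rho/100$. Then on $[-n,n]$ the leaf $x'$ is $\rho/2$-spread, and
$$n\max|\dot\ell|\le5|\ell_0|+CM^7/Q,\qquad n\operatorname{osc}\dot\ell\le M^{-42}|\ell_0|+CM^7/Q .$$

*Proof.* Assume $\ell>0$, and put $E=M^{-43}\ell_0+M^7/Q$. Estimate (4) holds as long as $|\ell|\le\rho/4$.

Suppose $|\dot\ell_0|>2\ell_0/n+4E/T$, and follow $\ell$ in the time direction in which it decreases. By (4), it decreases by at least $|\dot\ell_0|/2$ at each step. It therefore changes sign within $n$ steps, which is impossible for leaves.

So $|\dot\ell_0|\le2\ell_0/n+4E/T$. By induction, (4) keeps $|\ell|\le\rho/4$ on $[-n,n]$ and gives both bounds. ∎

For $H=g^q-p$ with $q\ge1$, put $d(H)=\max|H-\mathrm{id}|$. Call $H$ an *$n$-closest return* if every $g^i-k$ with $0<|i|\le n$ either is a power of $H$ or satisfies $|i\omega-k|>|q\omega-p|$.

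**Lemma 4.** Let $H$ be an $n$-closest return with $1\le n\le4T$ and $d(H)\ge\mu$. Then some leaf satisfies $\|x_i-x_j\|\ge d(H)/2$ whenever $i,j\in[-10n,10n]$ and $0<|i-j|\le n$.

*Proof.* For a leaf $x$, the sequence $\ell=Hx-x$ has constant sign. We claim that
$$\|x_i-x_j\|\ge\min(|\ell_i|,|\ell_j|)\qquad(0<|i-j|\le n).\tag{5}$$
Write $x_i-k=E(x_j)$, where $E=g^{i-j}-k$. If $E$ is a power of $H$, the claim follows because $H$-orbits are monotone.

Otherwise, after possibly exchanging $i$ and $j$, both $EH$ and $EH^{-1}$ have positive rotation number. Hence $E^{-1}<H<E$. This gives $E(x_j)-x_j\ge\ell_j$ if $\ell\ge0$, and $E(x_j)-x_j\ge-\ell_i$ if $\ell\le0$. So (5) holds. The same argument with $H^{-1}$ gives (5) for the leaf $Hx$, with the same $\ell$.

Now choose $x_0$ with $|\ell_0|=d(H)$. Let $J\ni0$ be the maximal subinterval of $[-10n,10n]$ on which $|\ell|\ge d(H)/2$. By (5), estimate (4) applies on $J$.

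Since $|\ell|$ is maximal at $0$, we have $|\dot\ell_0|\le\operatorname{osc}\dot\ell$. So (4) gives $T\max|\dot\ell|=o(d(H))$. Hence $J$ is the whole interval, and (5) finishes the proof. ∎

For $q\le8T$, let $L$ be the scale with $Kq\le L<K^2q$, and put $A=\lambda\sqrt{q/L}$.

**(E2)** For every such $q$, and every reference $\bar x$ at scale $L$ that is $1/(20q)$-separated on $[0,q-1]$, the function $P(t)=\sum_{j=0}^{q-1}V_L(\bar x_j+t)$ satisfies
$$|P(t+2/L)-2P(t+1/L)+P(t)|\ge cA/L$$
for some $t\in[0,(M-2)/L]$.

We use a standard consequence of the Paley–Zygmund inequality:
$$\mathbb EX=0,\quad\mathbb EX^2\ge c\Sigma^2,\quad\mathbb EX^4\le C\Sigma^4\quad\Longrightarrow\quad\mathbb P(X\ge c'\Sigma)\ge c'.\tag{6}$$
The second differences at $t=10i/L$, for $0\le i<M/20$, involve disjoint sets of signs. Each satisfies (6) with $\Sigma=A/L$. So (E2) fails with probability at most $Q^{11}e^{-cM}$. We assume (E2).

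**Lemma 5.** $d(g^q-p)\ge\mu$ for all $p$ and all $1\le q\le8T$.

*Proof.* Suppose that $G=g^q-p$ has $d(G)<\mu$. Passing to a root of $G$, we may assume $\gcd(p,q)=1$. With $L$ and $A$ as above,
$$\mu L\le CM^{-97},\qquad qAL\le CM^{-94},\qquad\mu^2\le\frac{100}K\cdot\frac{qA}L .\tag{7}$$

*Step 1: a well-spaced leaf.* We find a leaf $x$ for which any $q$ consecutive points with indices in $[-2q,2q]$ are $1/(5q)$-separated. For $q\le2$, every leaf works.

For $q\ge3$, choose $1\le q'<q/2$ and $p'$ with $|q'p-qp'|=1$. Since $|q\omega-p|<\mu=o(1/q)$, the map $H=g^{q'}-p'$ is a $\lfloor q/2\rfloor$-closest return, and $d(H)\ge1/(2q)$. Lemma 4 handles index differences up to $q/2$. The bound $\|x_{j+q}-x_j\|<\mu$ handles the rest.

*Step 2: nearby leaves.* For $0\le t\le M/L$, let $x^t$ be the leaf through $x_0+t$. The difference $x^t-x$ changes by at most $2\mu$ between times $0$ and $q$. Lemma 3 and (7) therefore give, on $[-q,q]$,
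$$[x^t-x-t]\le M^{-40}/L,\qquad[Gx-x]\le M^{-40}/L .$$
Along each $x^t$, Lemma 2 with $\rho=1/(10q)$ gives
$$\sigma(\phi_{<L}')\lesssim M^{-47}AL,\quad\sigma(\phi_L)\lesssim M^3A,\quad\sigma(\phi_L')\lesssim M^3AL,\quad\sigma(\phi_{>L})\lesssim M^{-47}A .$$

Let $\bar x$ be the reference of $x$ at scale $L$. Summing the equation for $x-\bar x$ twice gives
$$[x-\bar x]\lesssim qM^3A+qM^{-47}AL\,[x-\bar x].$$
By (7), $[x-\bar x]\le M^{-40}/L$. In particular, (E2) applies to $\bar x$.

*Step 3: the contradiction.* Let $J\ni0$ be an interval of $q$ integers. Apply (1), replacing each negative index $j$ by $j+q$ in the terms of scale $L$. Step 2 gives
$$\sum_J\phi(x_j^t)=\sum_J\phi_{<L}(x_j)+P'(t)+O(M^{-30}A).$$
Summing over the $q$ such intervals, we get
$$(G+G^{-1}-2\,\mathrm{id})(x_0+t)=\text{const}+qP'(t)+O(qM^{-30}A).\tag{8}$$

On the other hand,
$$\int_a^b(G-\mathrm{id})+\int_{Ga}^{Gb}(G^{-1}-\mathrm{id})=-\tfrac12(G-\mathrm{id})^2\Big|_a^b .$$
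So the left side of (8) has integral $O(\mu^2)$ over every interval. Integrate (8) over two adjacent intervals of length $1/L$ and subtract. By (7), every second difference in (E2) is $o(A/L)$. This contradicts (E2). ∎

There is always a $4T$-closest return with $q\le8T$. If $\omega=p/q$ in lowest terms with $q\le8T$, take this pair. Otherwise, minimize $|q\omega-p|$ over $1\le q\le4T$.

Lemmas 4 and 5 now give a leaf $x$ that is $5K/Q$-separated on $I=[-2T,2T]$.

### 2.5. Confinement

**Lemma 6.** The reference $\bar x$ of this leaf at scale $Q$ is $4K/Q$-separated on $I$, and
$$|g(\bar x_j+t)-\bar x_{j+1}-t|\lesssim v\qquad\text{for }0\le j\le T,\quad|t|\le M^3(\log M)/Q .$$

*Proof.* By (1) and (3), the increments of $x-\bar x$ are $\lesssim M^3(\Lambda[x-\bar x]+v)$. Hence $[x-\bar x]\le M^7/Q$, which proves the separation.

*Claim.* If $\bar x+z$ is a leaf and $[z]\le M^8/Q$ on a subinterval of $I$, then $\operatorname{osc}\dot z\lesssim v$ there.

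Consider a block of length $n$ in that subinterval. Let $\tilde z$ be the affine sequence with the same endpoints as $z$, and let $\nu$ be its slope. Up to terms fixed by the endpoints, the action of $\bar x+z$ is
$$\sum\Big(\tfrac12\dot z_j^2+W_j(z_j)+V_Q(\bar x_j+z_j)\Big),$$
where $W_j(t)=V_{<Q}(\bar x_j+t)-V_{<Q}(\bar x_j)-\phi_{<Q}(\bar x_j)t$.

By (1) and (3), the sum of the $W_j$ is $\lesssim M^3\Lambda(M^8/Q)^2\le Nv^2$ in modulus, for both $z$ and $\tilde z$. The sum of the $V_Q$ is $\lesssim(N+n)v^2$ in modulus, by (3) for $z$ and by (E1) for $\tilde z$. Lemma 1(b) therefore gives
$$\sum(\dot z_j-\nu)^2\lesssim(N+n)v^2 .$$

So if $n\ge N$, the mean of $\dot z$ on the block differs by $\lesssim v$ from its mean on either half. After $O(\log M)$ bisections, the blocks have length at most $N$. On these, (1) and (3) give $\operatorname{osc}\dot z\lesssim v$ directly. This proves the claim.

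Applied to $x$, the claim gives $|\dot x-\dot{\bar x}|\lesssim v$, and hence $|x-\bar x|\lesssim Tv=M^3/Q$.

Now let $x+\ell$ be the leaf through $\bar x_j+t$ at time $j$. Then $|\ell_j|\lesssim Tv$. By Lemma 3, the claim applies to this leaf on $[j-T,j+T]$, so $\operatorname{osc}\dot\ell\lesssim v$ there. Since $\ell$ keeps its sign,
$$|\dot\ell_j|\le|\ell_j|/T+\operatorname{osc}\dot\ell\lesssim v .$$
Together with $|\dot x-\dot{\bar x}|\lesssim v$, this proves the lemma. ∎

### 2.6. An accelerating orbit crosses the band

Condition on the scales below $Q$. Let $\bar x$ be any reference at scale $Q$ that is $4K/Q$-separated on $I$, and put $n=M^2N$.

For each $a=0,n,\dots,(M-1)n$, we run a trial on $[a,a+n]$. Start from $w_a=0$ and $\dot w_a=-c_1Mv$, and solve
$$\Delta w_j=\phi_{<Q}(\bar x_j+w_j)-\phi_{<Q}(\bar x_j)+\phi_Q(\bar x_j+\hat w_j).$$
Here $\hat w_j$ is $w_j$ truncated to $[-K/Q,K/Q]$.

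By separation, different times use disjoint sets of signs. So the trials are independent, and
$$X_j=\sum_{a<i\le j}\phi_Q(\bar x_i+\hat w_i)$$
is a martingale. Its increments are bounded by $Cv/\sqrt N$ and have conditional variance at least $cv^2/N$.

By (6) and Doob's inequality, there are constants $c_1,c,C>0$ such that the event
$$X_{a+n}\ge3c_1Mv,\qquad\max|X_j|\le CMv$$
has probability at least $c$. Call such a trial successful.

**(E3)** Every such reference has a successful trial.

This fails with probability at most $Q^{10}(1-c)^M$.

Assume (E1)–(E3), and take a successful trial for the reference of Lemma 6. By (1) and (3), the scales below $Q$ change $\dot w$ by an amount
$$\lesssim M^3\Lambda[w]\le2M^{-45}\max|\dot w| .$$
Hence $|\dot w|\le CMv$, $|w|\le CM^3/Q$ and $\dot w_{a+n}\ge c_1Mv$. The truncation is inactive, so $y=\bar x+w$ is an orbit segment.

Since $M$ exceeds every fixed power of $\log M$, Lemma 6 gives
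$$y_{a+1}<g(y_a)\qquad\text{and}\qquad y_{a+n+1}>g(y_{a+n}).$$
This contradicts Lemma 1(a). Theorem A is proved. ∎

## 3. Proof of Theorems B and C

### 3.1. Setting

We may assume $r=5/2+3\eta$ with $0<\eta\le1/10$. Fix $\delta>0$ sufficiently small in terms of $\eta$. Exponents written $O(\delta)$ have absolute implied constants.

The map has a generating function $h(x,x')$ with $h(x+1,x'+1)=h(x,x')$. Its orbits solve
$$\partial_2h(x_{n-1},x_n)+\partial_1h(x_n,x_{n+1})=0 .$$

* In Theorem B, fix a compact interval $I\subset(\alpha(a),\alpha(b))$. For $x'-x$ near $I$, the function $h$ is bounded in $C^{r+1}$. As $\varepsilon\to0$, it tends uniformly to $h^0(x'-x)$, where $(h^0)'=\alpha^{-1}$. Multiply $h$ and $h^0$ by a cutoff in $x'-x$ that equals $1$ near $I$.
* In Theorem C, take $I=[0,1]$, $h^0(y)=y^2/2$ and $h=h^0(x'-x)+V(x)$, where $V'=\phi$.

Put $Q_j=2^{(1+\delta)^j}$ and $s_j=1/Q_j$. We smooth at scale $s_j$ by convolution with a kernel whose Fourier transform is smooth, even, compactly supported and equal to $1$ near $0$.

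Fix a large $J$. Let $h_j$ be the smoothing of $h^0$ for $j\le J$, and the smoothing of $h$ for $j>J$. We take $\varepsilon$ small in terms of $J$, and $o(1)$ refers to $J\to\infty$. Only indices with $Q_j\ge Q_J^{1/2}$ will occur.

Standard smoothing estimates give $h_j\to h$ in $C^2$. They also give, for $\omega\in I$,
$$-\partial_{12}h_j=(h^0)''(\omega)+o(1)\qquad\text{when }x'-x=\omega+o(1),\quad|\Im x|,|\Im x'|\le100s_j .\tag{9}$$

For $j\ge J$, write $h_{j+1}-h_j=Q_j^{-r-1}P$ and $Q=Q_{j+1}$. Then $P$ is entire, and one of the following holds.

1. $|P(x,x')|\le Ce^{CQ(|\Im x|+|\Im x'|)}$.
2. $P$ is a trigonometric polynomial in $x$ alone, with frequencies $cQ_j\le|k|\le CQ$ and $\|P\|_{L^2}\le C$.

Case 2 is needed only in Theorem C, for $j>J$. It implies the bound of case 1 with an extra factor $Q^{1/2}$.

Fix $\gamma>0$ before choosing $J$; constants may depend on $\gamma$ and $\delta$. Let $\Omega_J$ be the set of $\omega\in I$ with $\|k\omega\|\ge\gamma|k|^{-1-\delta}$ for all $k\ne0$. Its complement in $I$ has measure $O(\gamma)$.

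Write $\nabla f(\theta)=f(\theta+\omega)-f(\theta)$. We use three standard facts about $\omega\in\Omega_J$.

* **(D1)** (Rüssmann [10].) Let $f$ be periodic, of mean zero, and analytic and bounded by $1$ on a strip. Then $\nabla w=f$ has a solution with $|w|\le C\sigma^{-1-\delta}$ on the strip narrowed by $\sigma$.
* **(D2)** Any $n$ consecutive multiples of $\omega$ are $Cn^{-1/(1+\delta)}$-dense modulo $1$.
* **(D3)** At most $CLn^{-1/(1+\delta)}$ integers $0<|k|\le L$ satisfy $\|k\omega\|\le1/n$.

### 3.2. The Newton scheme

For a generating function $k$, put
$$E_k(\theta)=\partial_1k(\theta,\theta+\omega)+\partial_2k(\theta-\omega,\theta).$$
This function has mean zero. We write $k\circ\Theta$ for $k(\Theta(\theta),\Theta(\theta'))$. If $E_{h\circ u}=0$ for a circle diffeomorphism $u$, then $u$ parametrizes an invariant circle with rotation number $\omega$.

**Lemma 7.** Let $k$ be real-analytic on $|\Im\theta|<10s$, $|\theta'-\theta-\omega|<s$, with $c\le|\partial_{12}k|\le C$. Suppose that $E_k(\theta)=e(\theta)-e(\theta-\omega)$, where $e$ is periodic and real-analytic, with $|e|\le s^{2+2\eta}$ on $|\Im\theta|<9s$.

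If $s$ is small, there is a periodic real-analytic $w$ on $|\Im\theta|<5s$ such that
$$E_{k\circ(\mathrm{id}+w)}=0,\qquad|w|\le s^{1+\eta},\qquad|\nabla w|\le s^{2+\eta}.$$

*Proof.* We describe one step. It starts from $|e|\le\epsilon$ and narrows both widths of the domain by $\sigma$, where $\epsilon\sigma^{-2-\delta}$ is small. A subscript "$-$" denotes evaluation at $\theta-\omega$.

Put $a(\theta)=-\partial_{12}k(\theta,\theta+\omega)$. Choose the constant $b$ so that $t=(e+b)/a$ has mean zero; then $|b|\le\epsilon$. Solve $\nabla w=t$ and put $\Theta=\mathrm{id}+w$. By (D1), $|w|\le C\epsilon\sigma^{-1-\delta}$.

Cauchy's estimates for $\partial_{12}k$ and $e$ give
$$\begin{aligned}E_{k\circ\Theta}/\Theta'&=\partial_1k(\Theta,\Theta+\omega+t)+\partial_2k(\Theta-\omega-t_-,\Theta)\\&=e(\Theta)-e(\Theta-\omega)-a(\Theta)t+a(\Theta-\omega)t_-+O(\epsilon^2/\sigma)\\&=\tilde e-\tilde e_-+O(\epsilon^2/\sigma),\end{aligned}$$
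where
$$\tilde e=e\circ\Theta+b-(a\circ\Theta)\,t=O(\epsilon^2\sigma^{-2-\delta}).$$

Since $\Theta'-\Theta'_-=t'_-=O(\epsilon/\sigma)$, it follows that
$$E_{k\circ\Theta}=\Theta'\tilde e-(\Theta'\tilde e)_-+O(\epsilon^2/\sigma).$$
The remainder has mean zero. By (D1), $k\circ\Theta$ satisfies the same hypothesis with $\epsilon$ replaced by $C\epsilon^2\sigma^{-2-\delta}$.

Iterate with $\sigma_n=2^{-n}s/10$. Initially $\epsilon s^{-2-\delta}\le s^\eta$, so the convergence is quadratic. The products of the derivatives $\Theta_n'$ stay close to $1$, which preserves the bounds on $\partial_{12}k$. The limit of the compositions satisfies $|w|\le Cs^{1+2\eta-\delta}$ and $|\nabla w|\le Cs^{2+2\eta}$. ∎

We now construct decreasing Borel sets $\Omega_j$ and, for $\omega\in\Omega_j$, solutions $u_j$ of $E_{h_j\circ u_j}=0$. Start with $u_j=\mathrm{id}$ for $j\le J$. We require $u_{j+1}=u_j\circ(\mathrm{id}+w_j)$, with
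$$|w_j|\le s_{j+1}^{1+\eta},\qquad|\nabla w_j|\le s_{j+1}^{2+\eta}\qquad\text{on }|\Im\theta|<5s_{j+1}.\tag{10}$$
All constructions are Borel in $\omega$.

Suppose the construction has reached stage $j$. For $i\le j$, define $g_i=g_{i,\omega}$ by $g_i(u_i(\theta))=u_i(\theta+\omega)$. By (10) and Cauchy's estimates, $u_i'=1+o(1)$ on $|\Im\theta|\le4s_i$, and
$$|g_i-g_{i-1}|\le2s_i^{2+\eta}\ \text{ on }|\Im x|\le3s_i,\qquad g_i''=o(1)\ \text{ on }|\Im x|\le2s_i.\tag{11}$$

### 3.3. Geometry of the circles

Let $F_i:(x_0,x_1)\mapsto(x_1,x_2)$ be the map generated by $h_i$. It preserves the measure $-\partial_{12}h_i\,dx\,dx'$, which is comparable to area. Around the circle with rotation number $\omega$, we use the coordinates
$$(x,x')=(u_i(\theta),\,u_i(\theta+\omega+t)).$$

**Lemma 8.** Let $\theta$ be real and $t$ complex, with $n|t|=o(s_i)$. For $|l|\le n$, the iterates $(\theta_l,t_l)$ under $F_i$ are analytic in $t$, and
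$$t_l=(1+o(1))\,t,\qquad x_l=u_i(\theta+l\omega)+(1+o(1))\,lt .$$

*Proof.* Put $m=-\partial_{12}(h_i\circ u_i)$ and $a(\theta)=m(\theta,\theta+\omega)$. We have $\theta_1=\theta_0+\omega+t_0$. Since $E_{h_i\circ u_i}=0$, the orbit equation is
$$\int_0^{t_1}m(\theta_1,\theta_1+\omega+\tau)\,d\tau=\int_0^{t_0}m(\theta_1-\omega-\tau,\theta_1)\,d\tau .$$
Thus $t_1$ is analytic, and $a(\theta_1)t_1=a(\theta_0)t_0\,(1+O(|t_0|/s_i))$.

Iterate this relation and use (9). The iterates stay in the domain because $|\Im\theta_l|\le2n|t|$. Negative times are symmetric. ∎

**Lemma 9.** For $\omega,\omega'\in\Omega_j$, $i\le j$ and real $x$,
$$g_{i,\omega'}(x)-g_{i,\omega}(x)=(1+o(1))(\omega'-\omega).$$

*Proof.* Assume $i>J$ and $\omega\ne\omega'$. Put $d_l=g_{l,\omega'}-g_{l,\omega}$, and let $D$ be a value of $d_i$ of maximal modulus.

Let $l\in[J,i]$ be the largest index such that $l=J$ or $s_l\ge|D|^{1/2-\delta}$. By (11), $d_l=d_i+o(D)$. If $l=J$, then $d_l=\omega'-\omega$ and we are done.

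Otherwise, follow the $F_l$-orbit on the circle $\omega'$, starting where $d_i=D$, for $n\approx|D|^{-1/2-2\delta/3}$ steps. Since $n|D|=o(s_l)$, Lemma 8 gives $d_l=(1+o(1))D$ along this orbit.

By (D2), the orbit is $o(\sqrt{|D|})$-dense. Interpolating between $|d_l|\le2|D|$ and $|d_l''|\le1$ gives $|d_l'|\le C\sqrt{|D|}$. Hence $d_l=(1+o(1))D$ everywhere.

So $t=(1+o(1))D$ on the whole circle $\omega'$. The time average of $t$ there is $\omega'-\omega$. ∎

### 3.4. Square-root cancellation

**Proposition 10.** Let $P$ and $Q=Q_{j+1}$ be as in §3.1, and put
$$f(\theta)=\frac d{d\theta}P(u_j(\theta),u_j(\theta+\omega)).$$
For $\omega\in\Omega_j$ outside a set of measure $CQ^{-\delta}$, the mean-zero solution of $\nabla e=f$ satisfies
$$|e|\le Q^{3/2+O(\delta)}\qquad\text{on }|\Im\theta|<9/Q .$$

For comparison, in case 1 the estimate (D1) gives only $Q^{2+\delta}$.

*Proof.* Call a quantity *negligible* if it is $O(Q^{-b})$ for every $b$. Split $I$ into intervals of length at most $1/Q$, and let $\mathcal W\ne\emptyset$ be the part of $\Omega_j$ in one of them. It suffices to discard measure at most $Q^{-1-\delta}$ from $\mathcal W$.

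**Step 1: decomposition by frequency along the circles.** Let $L$ run through $L_0,2L_0,4L_0,\dots$ up to $CQ$, where $L_0=Q^{1/2+5\delta}$. Let $i=i(L)$ be the largest index with $Q_i\le L^{1-3\delta}$. Then $i\le j$, and
$$L^{-1+3\delta}\le s_i\le L^{-1+4\delta}\le Q^{-1/2},\qquad s_{i+1}^{2+\eta}\le L^{-2},\qquad s_{i+1}^{1+\eta}\le L^{-1}.\tag{12}$$

Fix $\omega_0\in\mathcal W$ and put $g_*=g_{i(L_0),\omega_0}$. Let $\omega\in\mathcal W$ and $i(L_0)\le l\le j$. Lemma 9 and (11) give $|g_l-g_*|\le C/Q$ on $\mathbb R$. By interpolation and Taylor's formula,
$$|g_l'-g_*'|\le CQ^{-1/2}\ \text{ on }\mathbb R,\qquad|g_l-g_*|\le C/Q\ \text{ on }|\Im x|\le2s_l.\tag{13}$$

For $|y|\le C/Q$, expand
$$P(x,g_*(x)+y)=\sum_kc_k(y)e^{2\pi\mathrm ikx}.$$
A contour shift shows that the terms with $|k|>CQ$ are negligible, together with their derivatives.

In case 1, the partial sums of this series are $O(\log Q)$ for real $x$. So by Bernstein's and Cauchy's inequalities and (13), the terms with $|k|\le L_0$ contribute $O(L_0\log Q)$ to $f$. In case 2 these terms vanish.

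It remains to treat the pieces
$$P_L(x,x')=\sum_{L<|k|\le2L}c_k(x'-g_*(x))\,e^{2\pi\mathrm ikx}.$$
Fix $L$, and write $i=i(L)$, $s=s_i$ and
$$p(\theta,t)=P_L(u_i(\theta),u_i(\theta+\omega+t)).$$
In case 1, (13) gives
$$|p|\le C(\log Q)\,e^{CL|\Im\theta|}\qquad\text{for }|\Im\theta|\le s,\quad|t|\le1/Q.\tag{14}$$
In case 2, $p$ does not depend on $t$, and (14) holds with an extra factor $Q^{1/2}$.

In both cases $\|p(\cdot,0)\|_{L^2}\le C\log Q$. Also, the Fourier coefficients $\hat p_k$ of $p(\cdot,0)$ are $O(Qe^{-s|k|})$ for $|k|>CL$, so these modes are negligible.

**Step 2: induction on scales.** Put $R=\lfloor L^\delta\rfloor$ and $n_0=\lceil Qs\rceil$. For $n=n_0,Rn_0,R^2n_0,\dots$ up to $Q^2$, define
$$\rho_n=\frac s{Rn},\qquad G_n=\bigcup_{\omega\in\mathcal W}\{|x'-g_{i,\omega}(x)|<\rho_n\},\qquad\Sigma_n=\sum_{l=0}^{n-1}P_L\circ F_i^l .$$
We claim that, with respect to the invariant measure on the cylinder,
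$$\int_{G_n}|\Sigma_n|^2\le Cns.\tag{15}$$

By Lemma 8, the first $n_0$ iterates of $G_{n_0}$ lie in the strip $|x'-g_*(x)|\le C/Q$. By Parseval's identity, the integral of $|P_L|^2$ over this strip is at most $C/Q$. Invariance then gives $\int_{G_{n_0}}|\Sigma_{n_0}|^2\le Cn_0^2/Q$, which is (15) for $n_0$.

To pass from $n$ to $Rn$, put $\rho=\rho_{Rn}$ and choose a maximal $\rho$-separated subset of $\mathcal W$. By Lemma 9, the tubes $|t|\le3\rho$ around the corresponding circles cover $G_{Rn}$. The tubes $|t|\le6\rho$ have bounded overlap and lie in $G_n$.

On each tube use the weight $\chi(t/\rho)$, where $0\le\chi\le1$ is smooth, equals $1$ on $[-3,3]$, and is supported in $[-4,4]$. Write
$$\Sigma_{Rn}=\sum_{b=0}^{R-1}\Sigma_n\circ F_i^{bn}$$
and expand the square. By Lemma 8 and invariance, the products of equal or adjacent blocks contribute at most $3R\int_{|t|\le6\rho}|\Sigma_n|^2$.

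The remaining products are sums of terms
$$\int\chi\cdot(P_L\circ F_i^l)\,(P_L\circ F_i^{l+d}),\qquad n\le d\le Rn .$$
In such a term, change variables by $F_i^l$, expand the last factor in $k$, and integrate in $t$ with $\theta$ fixed. The phase is $2\pi kx_d(\theta,t)$.

Apply Lemma 8 and (13) on the complex disc $|t|\le10\rho$, and then Cauchy's estimates. On the support of the integrand, this gives the following.

* The $\nu$-th $t$-derivative of the amplitude is $O_\nu(Q\rho^{-\nu})$.
* $\partial_tx_d=(1+o(1))d$, and $\partial_t^\nu x_d=O_\nu(d\rho^{1-\nu})$.

Moreover, $|k|d\rho\ge Ls/R^2\ge L^\delta$. Repeated integration by parts shows that the term is negligible.

There are only polynomially many terms and tubes. Hence
$$\int_{G_{Rn}}|\Sigma_{Rn}|^2\le CR\int_{G_n}|\Sigma_n|^2+\text{negligible}.$$
The number of steps is $O(1/\delta)$, so (15) follows.

**Step 3: small divisors.** By Lemma 9, (15) implies
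$$\int_{\mathcal W}\int_0^1\Big|\sum_{l<n}p(\theta+l\omega,0)\Big|^2d\theta\,d\omega\le Cns .$$
There are $O(\log Q)$ pairs $(L,n)$. By Chebyshev's inequality, after discarding measure $Q^{-1-\delta}$, the inner integral is at most $Q^{1+2\delta}ns$ for all of them.

Parseval's identity and (12) then give
$$\sum_{\|k\omega\|\le1/(2n)}|\hat p_k|^2\le\frac{Q^{1+O(\delta)}}{Ln}.\tag{16}$$
This extends to all $1\le n\le Q^{3/2}$. Between two terms of the progression we lose a factor $R$. For $n\le n_0$ we use the $L^2$ bound on $p$.

Group the integers $0<|k|\le CL$ dyadically according to $\|k\omega\|\approx1/n$. By Cauchy–Schwarz, (16) and (D3), each group contributes to $\sum|\hat p_k|/\|k\omega\|$ at most
$$Q^{O(\delta)}\,n\Big(\frac Q{Ln}\Big)^{1/2}\Big(\frac Ln\Big)^{1/2}=Q^{1/2+O(\delta)} .$$
Therefore $p(\cdot,0)=\hat p_0+\nabla S$, where on $\mathbb R$
$$|S'|\le LA,\qquad|S''|\le L^2A,\qquad A=Q^{1/2+O(\delta)}\ge Q^{1/2}.$$

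**Step 4: passage to stage $j$.** Write $u_j=u_i\circ\Theta$ and $\tau=\Theta(\theta+\omega)-\Theta(\theta)-\omega$. With $x=u_j(\theta)$, we have
$$\tau=u_i^{-1}(g_j(x))-u_i^{-1}(g_i(x)).$$
So (11) and (12) give $|\tau|\le CL^{-2}$ and $|\tau'|\le CL^{-1}$ on $\mathbb R$.

Now
$$P_L(u_j(\theta),u_j(\theta+\omega))=\hat p_0+\nabla(S\circ\Theta)+\mathcal R(\Theta,\tau),$$
where
$$\mathcal R(\theta,t)=p(\theta,t)-p(\theta,0)+S(\theta+\omega)-S(\theta+\omega+t).$$
By (14) and Step 3, $|\partial_t\mathcal R|\le CLA$ and $|\partial_\theta\mathcal R|\le CL^2A|t|$. In case 2, the two $p$-terms simply cancel. Hence the derivative of $\mathcal R(\Theta,\tau)$ is $O(A)$.

Summing over $L$ and adding the terms discarded in Step 1, we obtain on $\mathbb R$
$$f=\nabla f_1+f_2,\qquad|f_1|\le Q^{3/2+O(\delta)},\qquad|f_2|\le Q^{1/2+O(\delta)} .$$
Consequently,
$$|e(\theta+n\omega)-e(\theta)|\le Q^{3/2+O(\delta)}\qquad\text{for }0\le n\le Q^{1+3\delta}.$$
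By (D2), these points $\theta+n\omega$ are $Q^{-1-\delta}$-dense.

A contour shift by $s_j$ shows that $f$, and hence $e$, is a trigonometric polynomial of degree $CQ$, up to an error that is negligible on $|\Im\theta|\le10/Q$. Bernstein's inequality now gives
$$\sup_{\mathbb R}|e|\le Q^{3/2+O(\delta)}+CQ^{-\delta}\sup_{\mathbb R}|e| .$$
This proves the bound on $\mathbb R$. Since the degree is $CQ$, the bound extends to $|\Im\theta|<9/Q$. ∎

### 3.5. Conclusion

Let $\Omega_{j+1}$ be $\Omega_j$ with the exceptional set of Proposition 10 removed. Put $k=h_{j+1}\circ u_j$ and $b(\theta)=\partial_2(P\circ u_j)(\theta,\theta+\omega)$. Then $b=O(Q)$ on $|\Im\theta|<9/Q$, and $b=0$ in case 2.

Since $E_{h_j\circ u_j}=0$,
$$E_k(\theta)=Q_j^{-r-1}\big(f(\theta)-b(\theta)+b(\theta-\omega)\big).$$
By Proposition 10, this has the form required in Lemma 7, with a function of size at most
$$Q_j^{-7/2-3\eta}\,Q^{3/2+O(\delta)}\le Q^{-2-2\eta}.$$
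Lemma 7 with $s=s_{j+1}$ gives (10), which completes the induction.

Let $\Omega=\bigcap_j\Omega_j$. Then
$$|I\setminus\Omega|\le O(\gamma)+C\sum_{j>J}Q_j^{-\delta}=O(\gamma)+o(1).$$
For $\omega\in\Omega$, (10) shows that $u_j$ converges in $C^1$ to a diffeomorphism $u$, and (11) shows that $g_j$ converges in $C^2$. In the limit $E_{h\circ u}=0$. This gives a $C^2$ invariant graph on which the map is $C^1$-conjugate to the rotation by $\omega$.

Lemma 9 passes to the limit. So in the coordinates $(x,x')$, the circles meet each vertical line in a set of measure $(1+o(1))|\Omega|$. They lie within $o(1)$ of the strip $x'-x\in I$. The change to the coordinates $(x,y)$ has bounded Jacobian.

Choose $I$ to be nearly the whole frequency interval, then $\gamma$ small, then $J$ large, and finally $\varepsilon$ small. The uncovered area is then less than $\kappa$. Theorems B and C are proved. ∎
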